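# Logarithmic nesting and quasi-polynomial sampling in optimal stopping: A monotone-operator analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study optimal stopping over $T$ dates, and more general recursions $V_t=\phi_t(\mathbb E_tV_{t+1})$, when the underlying process is arbitrary and can only be simulated. The known dimension-free methods need a number of samples that is exponential in $T$ or in the inverse accuracy $1/\epsilon$. We recast the recursion as a monotone equation over martingales and solve it by linearly convergent iterations, although neither discounting nor strong convexity is present. For optimal stopping, this determines how many nested conditional expectations are needed uniformly in $T$: the answer is $\Theta(\log(1/\epsilon))$, whereas the previous bound was $O(1/\epsilon)$. We also obtain algorithms whose cost is quasi-polynomial in $T$ and $1/\epsilon$, both for optimal stopping and for two-player stopping games.

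## 1 INTRODUCTION

We consider the backward recursion

$$
V_T=\phi_T,\qquad V_t=\phi_t(\mathbb E_tV_{t+1})\quad(1\le t<T),\qquad V_0=\mathbb EV_1, \tag{1}
$$

where $\mathbb E_t$ is the expectation given the history $\xi_{1:t}$ of a stochastic process. The terminal payoff $\phi_T$ is a function of $\xi_{1:T}$, and each *link* $\phi_t:\mathbb R\to\mathbb R$ may depend measurably on $\xi_{1:t}$. We assume no Markov property, no density and no bound on the dimension. An algorithm can evaluate the links and, given any history, draw the next state.

Our goal is to approximate $V_0,\dots,V_T$ with few samples and few levels of nested expectations. We work under one of two conditions, the second being a special case of the first:

- **C1.** Each link is nondecreasing and $1$-Lipschitz, and $\mathbb EV_t^2\le1$ for all $t$.
- **C2.** $\phi_T=g_T$ and $\phi_t(x)=\max\{g_t,x\}$, for payoffs $g_t=g_t(\xi_{1:t})\in[0,1]$.

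The moment bound in C1 only fixes the unit of accuracy. These conditions cover the following problems.

**Optimal stopping.** Under C2, $V_0=\sup_\tau\mathbb Eg_\tau$, where $\tau$ ranges over stopping times. Pricing a path-dependent Bermudan option is the standard example. By duality (Davis and Karatzas, 1994; Rogers, 2002; Haugh and Kogan, 2004),

$$
V_0=\min_M\max_\pi\ \mathbb E\sum_{t=1}^T\pi_t(g_t-M_t), \tag{2}
$$

where $M$ is a martingale started at zero and $\pi$ is a random probability vector, not necessarily adapted. This bilinear saddle-point problem has no curvature in either variable.

**Stopping games.** Let $0\le g_t\le\bar g_t\le1$ and $g_T=\bar g_T$. Two players choose stopping times $\tau$ and $\sigma$. The second pays the first $g_\tau$ if $\tau\le\sigma$, and $\bar g_\sigma$ otherwise (Dynkin, 1969; Kifer, 2000). The value solves (1) with $\phi_t(x)=\min\{\bar g_t,\max\{g_t,x\}\}$. These links are neither convex nor concave, but they satisfy C1.

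**Dissipative backward equations.** The implicit Euler scheme for a scalar backward stochastic differential equation reads $V_t=\mathbb E_tV_{t+1}+hf_t(V_t)$. If $f_t$ is continuous and nonincreasing, then $\phi_t=(\mathrm{Id}-hf_t)^{-1}$ is nondecreasing and $1$-Lipschitz, however stiff $f_t$ is.

*Table 1: Dimension-free guarantees for accuracy $\epsilon$.*

| Asm. | References | Nesting depth | Samples |
|---|---|---|---|
| C1 | random trees, as in Broadie and Glasserman (1997) | $T$ | $(T/\epsilon)^{O(T)}$ |
| C1 | **this paper** | $O(\log T\,\log(T/\epsilon))$ | $(T/\epsilon)^{O(\log^2T)}$ |
| C2 | Goldberg and Chen (2018) | $O(1/\epsilon)$ | $e^{\mathrm{poly}(1/\epsilon)}\,T^{O(1/\epsilon)}$ |
| C2 | **this paper** | $\Theta(\log(1/\epsilon))$ | $(T\log(1/\epsilon))^{O(\log(1/\epsilon))}$ |

### 1.1 Related work

Regression methods (Longstaff and Schwartz, 2001) are standard in practice, but their accuracy depends on a good choice of basis functions. Methods that need no such choice nest conditional expectations, and their cost is exponential in the depth of the nesting. Policy improvement (Kolodko and Schoenmakers, 2006) and dual improvement (Chen and Glasserman, 2007) are exact after about $T$ levels. Multilevel estimators reach or approach the rate $\epsilon^{-2}$ for fixed $T$, with constants exponential in $T$ (Zhou et al., 2023; Syed and Wang, 2023). With a discount factor, Beck et al. (2023) obtain a cost polynomial in $1/\epsilon$, but the exponent diverges as the discount factor tends to one.

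The closest work is that of Goldberg and Chen (2018). Under C2, they construct an expansion whose first $k$ terms have depth $k$ and error at most $1/(k+1)$, for every $T$. This order is attained for their expansion. Their result leaves two questions open. What is the best possible trade-off between depth and accuracy? Can the exponential dependence on both $T$ and $1/\epsilon$ be avoided? We are not aware of an answer to either, nor of a comparable general guarantee for stopping games.

Our interest in contractive iterations, which tolerate inexact updates, comes from Dirren et al. (2025), who study deterministic bilinear saddle-point problems. They obtain contractivity without strong convexity by showing that the coupling makes a monotone operator inverse Lipschitz. They also combine, in a weighted norm, two steps that each contract only part of the variable. Their rank and smoothness conditions do not hold for (2).

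### 1.2 Contributions

We answer both questions.

- We associate with (1) an operator on martingales that is $\frac12$-strongly monotone and $O(\log T)$-Lipschitz under C1. This gives a contraction for an undiscounted problem, with a rate that depends only logarithmically on the horizon.
- Under C2, we give an iteration whose error after $k$ levels is at most $100\rho^k$, for an absolute constant $\rho<1$. We also show that no formula of depth $k$ can guarantee an error below $4^{-k}/2$. The optimal depth is therefore $\Theta(\log(1/\epsilon))$.
- We implement both iterations by simulation, at the costs in Table 1, and obtain near-optimal strategies. For example, when $T=1/\epsilon$, the cost of optimal stopping falls from $\exp(\Omega(T))$ for the methods above to $\exp(O(\log^2T))$.

We do not obtain a polynomial sample bound, and our constants are far too large for direct numerical use.

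Section 2 derives the operator and the identity behind the analysis. Section 3 states the results, and Section 4 discusses what remains open. All proofs are in the appendices.

### 1.3 Preliminaries

**Notation.** We assume $T\ge2$ and $0<\epsilon\le\frac12$. Logarithms written $\log$ are in base two, and the constants in $O(\cdot)$ are absolute. The $L^2$ norm of a random variable is $\|\cdot\|_2$.

The states take values in standard Borel spaces. To accommodate randomized algorithms, we attach an independent random seed $U_t$ to each date and let $\mathbb E_t$ condition on $\mathcal G_t=\sigma(\xi_{1:t},U_{1:t})$, with $\mathcal G_0$ trivial. This does not change (1). Relations between random variables hold almost surely.

The Hilbert space of martingale differences is

$$
\mathcal H=\{m=(m_1,\dots,m_T): m_t\in L^2(\mathcal G_t),\ \mathbb E_{t-1}m_t=0\},\qquad \langle m,m'\rangle=\mathbb E\sum_t m_tm'_t .
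$$

**Nesting depth.** The next definition follows the notion of rank of Hoover and Keisler (1984).

**Definition 1 (Depth).** Under C2, a *formula of depth $0$* is a bounded Borel function of $(g_1,\dots,g_T)$. A *formula of depth $k+1$* is a bounded Borel function of finitely many formulas of depth $k$ and of their conditional expectations $\mathbb E_t$, $0\le t\le T$. An *estimate of depth $k$* is the mean of a formula of depth $k-1$. The functions may depend on $T$ and $k$, but not on the problem.

Under C1 we count depth in the same way, with the links in place of the payoffs.

**Operator theory.** A map $F:\mathcal H\to\mathcal H$ is *$\mu$-strongly monotone* if $\langle F(m)-F(m'),m-m'\rangle\ge\mu\|m-m'\|^2$ for all $m,m'$. Such a map is *$\mu$-inverse Lipschitz*, meaning that $\|F(m)-F(m')\|\ge\mu\|m-m'\|$. A map is *contractive* with rate $\rho<1$ if it is $\rho$-Lipschitz.

## 2 COMMON ANALYSIS STRATEGY

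**Algorithm derivation.** Let $m^\star_t=V_t-\mathbb E_{t-1}V_t$. If $m^\star$ were known, (1) could be solved along each path without taking any expectation. For $m\in\mathcal H$ we therefore define

$$
Y_T(m)=\phi_T,\qquad Y_t(m)=\phi_t\big(Y_{t+1}(m)-m_{t+1}\big)\quad(1\le t<T). \tag{3}
$$

The process $Y(m)$ is in general not adapted, but $Y_t(m^\star)=V_t$. Hence $m^\star$ is a zero of the operator

$$
F=\mathrm{Id}-G,\qquad G(m)_t=(\mathbb E_t-\mathbb E_{t-1})Y_t(m). \tag{4}
$$

Both of our algorithms start from $m^0=0$ and $v^0=0$. Iteration $j$ solves a recursion of the form (3) with $m=m^j$ to obtain $Y^j$, and computes

$$
v^{j+1}_t=\mathbb E_tY^j_t,\qquad v^{j+1}_0=\mathbb EY^j_1,\qquad G^j_t=(\mathbb E_t-\mathbb E_{t-1})Y^j_t . \tag{5}
$$

It then uses $G^j$ to update the martingale. Each iteration adds one level of nesting, so $v_0^n$ has depth $n$.

**Main idea.** The pathwise recursion (3) is known; see Kühn et al. (2007) for games and Bender et al. (2017) for backward equations. For optimal stopping, the undamped iteration $m\mapsto G(m)$ is essentially the dual improvement of Chen and Glasserman (2007). What we add is the monotone structure of $F$. It rests on a discrete energy identity that does not require adapted processes.

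**Proposition 1.** *Let $d\in\mathcal H$, and let $y_1,\dots,y_T\in L^2$ with $y_T=0$. Put*

$$
x_u=y_{u+1}-d_{u+1},\qquad p_u=(\mathbb E_u-\mathbb E_{u-1})y_u .
$$

*Fix $0\le t<T$. For $u>t$, let $w_u\in(0,1]$ be $\mathcal G_{u-1}$-measurable, with $w_{t+1}=1$. Then*

$$
\mathbb E_t\sum_{u>t}w_u\,(d_u^2-2d_up_u)=\mathbb E_t\Big[x_t^2+\sum_{u=t+1}^{T-1}\big(w_{u+1}x_u^2-w_uy_u^2\big)\Big]. \tag{6}
$$

We apply (6) with $d$ the difference of two elements of $\mathcal H$ and $y$ the difference of the corresponding pathwise solutions. With $w=1$, nonexpansiveness of the links makes the right side nonnegative. The term $d_u^2$, which comes from the coupling between consecutive dates, then makes $F$ strongly monotone.

Under C2 the links also dissipate error whenever stopping is strictly optimal. This permits decreasing weights, which remove the horizon from the estimates. In the weighted norms, neither the martingale update nor the value update contracts alone, but together they do, as in the partial contractivity argument of Dirren et al. (2025).

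Finally, geometric decay of errors means that the noise of simulation does not build up across levels. In summary:

**Theorem 1.** *Under C1, problem (1) can be solved to accuracy $\epsilon$ at cost $(T/\epsilon)^{O(\log^2T)}$. Under C2, it can be solved at cost $(T\log(1/\epsilon))^{O(\log(1/\epsilon))}$, and the smallest depth that guarantees accuracy $\epsilon$ for every horizon is $\Theta(\log(1/\epsilon))$.*

## 3 MAIN RESULTS

### 3.1 Martingale extragradient method

The first method applies the extragradient scheme of Korpelevich (1976) to $F$. Let

$$
L=6\log T+120 .
$$

> **Algorithm 1** (Martingale extragradient method)
>
> Set $\alpha=1/(2L)$. For $j=0,1,\dots$:
> 1. Compute $Y^j=Y(m^j)$, and then $v^{j+1}$ and $G^j$ by (5).
> 2. Set $m^{j+1}=m^{2\lfloor j/2\rfloor}-\alpha\,(m^j-G^j)$.

Its analysis uses two properties of $F$.

**Lemma 1.** *Under C1, $F$ is $\frac12$-strongly monotone. In particular, it is $\frac12$-inverse Lipschitz and $m^\star$ is its only zero.*

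**Lemma 2.** *Under C1, $F$ is $L$-Lipschitz.*

A date-by-date estimate would give only a Lipschitz constant of order $\sqrt T$. To obtain the logarithm, we decompose martingale paths according to the size of their oscillations. This device is classical in variation estimates (Lépingle, 1976; Pisier and Xu, 1988; see also Friz and Zorin-Kranich, 2023).

**Theorem 2 (Linear convergence under C1).** *Let C1 hold.*

1. *The map $\mathrm{Id}-F/(2L^2)$ is contractive with rate $\sqrt{1-1/(4L^2)}$.*
2. *Let $\rho=(1-\alpha/8)^{1/4}$. Run Algorithm 1 with $G^i+e^i$ in place of $G^i$, where $e^i\in\mathcal H$ and $\|e^i\|\le\sqrt T\rho^i/5$ for all $i<j$. Then*

$$
\|m^j-m^\star\|\le2\sqrt T\rho^j,\qquad \Big\|\max_{0\le t\le T}|v^{j+1}_t-V_t|\Big\|_2\le16\sqrt T\rho^j .
$$

Depth $O(\log T\log(T/\epsilon))$ is therefore sufficient under C1. No convexity of the links is needed, so the result includes stopping games.

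### 3.2 Clipped martingale method

Under C2 we can remove the dependence on $T$. The second method confines the pathwise solution to a shrinking tube around the current value estimate.

> **Algorithm 2** (Clipped martingale method)
>
> Set $\alpha=5\cdot10^{-7}$, $\rho=1-\alpha/8$ and $s_j=100\rho^j$. For $j=0,1,\dots$:
> 1. Set $Y^j_T=g_T$. For $t=T-1,\dots,1$, let $Y_t^j$ be the projection of $\max\{g_t,\,Y^j_{t+1}-m^j_{t+1}\}$ onto $[v^j_t-2s_j,\ v^j_t+2s_j]$.
> 2. Compute $v^{j+1}$ and $G^j$ by (5).
> 3. Set $m^{j+1}=(1-\alpha)m^j+\alpha G^j$.

Let $b_u=V_u-\mathbb E_uV_{u+1}\ge0$. For a date $0\le t<T$ and a scale $s>0$, define

$$
w_{t+1}=1,\qquad w_{u+1}=\frac{w_u}{1+b_u/(3s)},\qquad \|d\|_{t,s}^2=\mathbb E_t\sum_{u>t}w_ud_u^2 . \tag{7}
$$

These conditional seminorms give little weight to dates that follow a strictly profitable opportunity to stop. They can only decrease when $s$ decreases. They depend on the unknown solution and are used only in the analysis.

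**Lemma 3 (Partial contractivity).** *Let C2 hold. Let $m\in\mathcal H$, and let $(v_t)_{t\ge1}$ be adapted. Assume that*

$$
|v_t-V_t|\le s\quad(1\le t\le T),\qquad \|m-m^\star\|_{t,s}\le s/100\quad(0\le t<T). \tag{8}
$$

*Let $(m^+,v^+)$ result from one iteration of Algorithm 2 at scale $s$. Then, for $0\le t<T$,*

$$
\|m^+-m^\star\|_{t,s}^2\le(1-\alpha)\|m-m^\star\|_{t,s}^2+81\alpha^2s^2, \tag{9}
$$

$$
|v_t^+-V_t|^2\le19\,s\,\|m-m^\star\|_{t,s}. \tag{10}
$$

By (9), the martingale error contracts down to a level set by the width of the tube. By (10), a small martingale error allows the tube to be narrowed.

**Theorem 3 (Linear convergence under C2).** *Under C2, Algorithm 2 satisfies*

$$
\max_{0\le t\le T}|v_t^j-V_t|\le100\rho^j\qquad\text{for all }j\ge0 .
$$

*The bound still holds if, for each $i<j$, the direction $G^i$ is perturbed by some $e^i\in\mathcal H$ with $\|e^i\|_{t,s_i}\le s_i/800$ for all $t$, and each $v_t^{i+1}$ is perturbed by at most $s_i/2$, in an adapted way for $t\ge1$.*

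The rate depends on neither the horizon nor the process. It replaces the rate $1/k$ of Goldberg and Chen (2018) by a geometric one. The next result shows that only the base of the exponential can be improved. Its construction is a quantitative variant of the examples of Hoover and Keisler (1984).

**Proposition 2 (Lower bound on the depth).** *For every $k\ge1$, there are two problems satisfying C2 with $T=2k$ whose values $V_0$ differ by $4^{-k}$, and on which every estimate of depth $k$ takes the same value.*

Accuracy $\epsilon$ thus requires depth at least $\frac12\log\frac1{2\epsilon}$ in the worst case.

### 3.3 Nested simulation

We now replace the expectations in (5) by samples. We use the multilevel principle of Giles (2008), in the recursive form of Hutzenthaler et al. (2020). Let

$$
\Delta^0_t=Y^0_t,\qquad \Delta^i_t=Y^i_t-Y^{i-1}_t\quad(i\ge1).
$$

> **Algorithm 3** (Simulated version of Algorithm 1 or 2, with integer parameter $K$)
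>
> The procedure $\mathrm{State}(n,\xi_{1:t})$ returns $(m_t^j,v_t^j)_{j\le n}$. For $j=0,\dots,n-1$:
> 1. For each $u\in\{t-1,t\}$ and $0\le i\le j$, perform $K4^{j-i}$ independent *rollouts*. A rollout simulates a continuation of $\xi_{1:u}$ up to date $T$, calls $\mathrm{State}(i,\cdot)$ with fresh randomness at each new history, and evaluates $\Delta^i_t$ on the resulting path. If $u=t$, it keeps the state already computed at date $t$.
> 2. Let $\hat Y^j_{t|u}$ be the sum over $i$ of the sample means.
> 3. Update $m_t$ and $v_t$, with $\hat Y^j_{t|u}$ in place of $\mathbb E_uY^j_t$.

The output is $\hat V_t=v^n_t$, projected onto $[0,1]$ in the case of Algorithm 2. At date zero, $v_0^n=\hat Y^{n-1}_{1|0}$. We charge $T$ units of cost for each rollout, in addition to its recursive calls. Up to a constant factor, this bounds the numbers of simulator calls, link evaluations and arithmetic operations.

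**Theorem 4 (Sample complexity).** *The parameters $n$ and $K$ can be chosen, depending only on $T$ and $\epsilon$, so that*

$$
\mathbb E\max_{0\le t\le T}|\hat V_t-V_t|^2\le\epsilon^2, \tag{11}
$$

*and the cost of computing each $\hat V_t$ is at most*

1. *$(T/\epsilon)^{O(\log^2T)}$ for Algorithm 1 under C1;*
2. *$(T\log(1/\epsilon))^{O(\log(1/\epsilon))}$ for Algorithm 2 under C2.*

For fixed $\epsilon$, the second bound is polynomial in $T$, with degree $O(\log(1/\epsilon))$ in place of the degree $O(1/\epsilon)$ of Goldberg and Chen (2018). For fixed $T$ and $\epsilon\to0$, the estimators of Zhou et al. (2023) and Syed and Wang (2023) remain preferable. The gain here concerns long horizons.

Since $\hat V_t$ is computed from the history up to date $t$, it can be used to make decisions online.

**Corollary 1.** *Consider a stopping game, let (11) hold, and define*

$$
\hat\tau=T\wedge\min\{t\ge1:\hat V_t\le g_t+\epsilon^{2/3}\}.
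$$

*Against every stopping time $\sigma$, the rule $\hat\tau$ has expected payoff at least $V_0-3\epsilon^{2/3}$. Under C2, it satisfies $\mathbb Eg_{\hat\tau}\ge V_0-3\epsilon^{2/3}$.*

An $\epsilon$-optimal strategy is therefore available within the bounds of Theorem 4.

## 4 EXTENSIONS

Proposition 2 bounds the depth, not the number of samples. Our algorithms branch at every date on every level, which causes the factor $T$ in the base of the bounds. Whether a cost polynomial in both $T$ and $1/\epsilon$ is possible remains open.

The weights (7) use the fact that $V$ is a supermartingale under C2. This fails for games, and we do not know whether depth $O(\log(1/\epsilon))$ suffices for them.

Proposition 1 and Lemma 1 hold, with the same proofs, for vector-valued recursions with nonexpansive links. Lemma 2 uses the order of the real line. A substitute for it would extend the method to systems of backward equations and to reflection in convex sets.

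## A Background Material

### A.1 Standard inequalities

Doob's inequality states that a square-integrable martingale $W$ with values in a Euclidean space satisfies $\|\max_t|W_t|\|_2\le2\|W_T\|_2$.

Hoeffding's inequality states that a sum $S$ of independent variables, with ranges of lengths $l_i$, satisfies $\mathbb P(|S-\mathbb ES|>a)\le2\exp(-2a^2/\sum_il_i^2)$.

### A.2 Size of the optimal martingale

Under C1, $\mathbb E(m^\star_t)^2\le\mathbb EV_t^2\le1$. Hence $\|m^\star\|\le\sqrt T$.

Under C2, $1-\mathbb E_{u-1}V_u\ge1-V_{u-1}\ge0$. Therefore

$$
\mathbb E_{u-1}(1-V_u)^2\ge(1-V_{u-1})^2+\mathbb E_{u-1}(m^\star_u)^2 .
$$

Summing over $u>t$ gives

$$
\mathbb E_t\sum_{u>t}(m_u^\star)^2\le1 . \tag{12}
$$

### A.3 Properties of the pathwise recursion

For a sequence $P=(P_0,\dots,P_T)$ with $P_0=0$, let

$$
|P|_\infty=\max_t|P_t|,\qquad |P|_{\rm var}=\sum_{t=1}^T|P_t-P_{t-1}| .
$$

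Given $a_0=0$ and $a_1,\dots,a_{T-1}\in[0,1]$, define a linear map $\mathcal S$ and a bilinear form $B$ on real sequences by

$$
(\mathcal SP)_T=P_T,\qquad(\mathcal SP)_t=(1-a_t)P_t+a_t(\mathcal SP)_{t+1},\qquad B(P,Q)=\sum_{t=1}^T(\mathcal SP)_t\,(Q_t-Q_{t-1}).
$$

**Lemma 4.** *We have $|\mathcal SP|_\infty\le|P|_\infty$ and*

$$
|B(P,Q)|\le\min\big\{|P|_\infty|Q|_{\rm var},\ 2|P|_{\rm var}|Q|_\infty\big\}. \tag{13}
$$

*Proof.* Each entry of $z=\mathcal SP$ is a convex combination of entries of $P$. This gives the first claim and the first bound in (13).

Since $z_t$ lies between $P_t$ and $z_{t+1}$,

$$
|z_{t+1}-z_t|+|z_t-P_t|=|z_{t+1}-P_t|\le|z_{t+1}-P_{t+1}|+|P_{t+1}-P_t| .
$$

Summing over $0\le t<T$ gives $|z|_{\rm var}\le|P|_{\rm var}$. Summation by parts yields $B(P,Q)=z_TQ_T-\sum_tQ_{t-1}(z_t-z_{t-1})$. As $z_0=0$, we have $|z_T|\le|z|_{\rm var}$, and the second bound follows. ∎

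Now let C1 hold and let $m,m'\in\mathcal H$. Put

$$
d=m-m',\qquad D_t=\sum_{u\le t}d_u,\qquad y_t=Y_t(m)-Y_t(m').
$$

The links are nondecreasing and $1$-Lipschitz. On each path we therefore have $y_t=a_t(y_{t+1}-d_{t+1})$ for some $a_t\in[0,1]$, which need not be adapted. Substitution gives $D_t-y_t=(1-a_t)D_t+a_t(D_{t+1}-y_{t+1})$, and $y_T=0$. With these coefficients,

$$
D_t-y_t=(\mathcal SD)_t\qquad(1\le t\le T). \tag{14}
$$

In particular $|y_t|\le2|D|_\infty$, and Doob's inequality gives

$$
\Big\|\max_t|Y_t(m)-Y_t(m')|\Big\|_2\le4\|m-m'\| . \tag{15}
$$

Taking $m'=m^\star$ shows that $Y_t(m)\in L^2$. Thus $F$ maps $\mathcal H$ into $\mathcal H$.

## B Omitted Proofs

Theorem 1 collects Theorems 3 and 4 and Proposition 2.

### B.1 Proof of Proposition 1

The variable $w_ud_u$ is $\mathcal G_u$-measurable and has zero mean given $\mathcal G_{u-1}$. Hence $\mathbb E_t[w_ud_up_u]=\mathbb E_t[w_ud_uy_u]$ for $u>t$. Moreover,

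$$
d_u^2-2d_uy_u=x_{u-1}^2-y_u^2 .
$$

Multiply by $w_u$, sum over $u>t$, and use $w_{t+1}=1$ and $y_T=0$. ∎

### B.2 Proof of Lemma 1

Use the notation of Appendix A.3, and apply (6) with $t=0$ and $w=1$. Here $p=G(m)-G(m')$. The right side is nonnegative because $|y_u|\le|x_u|$. Thus $\langle d,p\rangle\le\frac12\|d\|^2$, and

$$
\langle F(m)-F(m'),d\rangle=\|d\|^2-\langle d,p\rangle\ge\tfrac12\|d\|^2. \qquad ∎
$$

### B.3 Proof of Lemma 2

We keep the notation of Appendix A.3. Let $\nu\in\mathcal H$ satisfy $\|\nu\|=\|d\|$, and put $N_t=\sum_{u\le t}\nu_u$. Since $(F(m)-F(m'))_t=(\mathbb E_t-\mathbb E_{t-1})(D_t-y_t)$, equation (14) gives

$$
\langle F(m)-F(m'),\nu\rangle=\mathbb E\,B(D,N).
$$

It suffices to show that $\mathbb E|B(D,N)|\le L\|d\|^2$.

*Step 1: approximation at each scale.* Consider the planar martingale $W=(D,N)$, and let $W^*=\max_t|W_t|$. Then

$$
\mathbb E|W_T|^2=2\|d\|^2,\qquad \mathbb E(W^*)^2\le8\|d\|^2 .
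$$

For $k\in\mathbb Z$, define stopping times by $\tau^k_0=0$ and

$$
\tau^k_{i+1}=\min\{t>\tau_i^k:\ |W_t-W_{\tau^k_i}|>2^k\},\qquad\min\varnothing=\infty .
$$

Let $W^k=(D^k,N^k)$ be equal to $W_{\tau_i^k}$ on $[\tau^k_i,\tau^k_{i+1})$, and put $\ell_k=|W^k|_{\rm var}$. By construction $|W-W^k|_\infty\le2^k$, so $|W^k-W^{k+1}|_\infty\le3\cdot2^k$.

*Step 2: a pathwise bound.* Let $J=\lceil\frac12\log T\rceil$. Paths with $W^*=0$ contribute nothing. On any other path, let $h$ be the integer with $2^{h-1}<W^*\le2^h$, so that $W^h=0$. By (13),

$$
\begin{aligned}
|B(D^k,N^k)-B(D^{k+1},N^{k+1})|&\le|B(D^k-D^{k+1},N^k)|+|B(D^{k+1},N^k-N^{k+1})|\\
&\le3\cdot2^k\ell_k+3\cdot2^{k+1}\ell_{k+1}.
\end{aligned}
$$

In the same way,

$$
|B(D,N)-B(D^k,N^k)|\le|B(D,N-N^k)|+|B(D-D^k,N^k)|\le2^{k+1}|D|_{\rm var}+2^k\ell_k .
$$

Use the second bound for $k=h-J$, and add the first for $h-J\le k<h$. Since $2^h<2W^*$, this gives

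$$
|B(D,N)|\le6\sum_{k=h-J}^{h-1}2^k\ell_k+2^{2-J}\,W^*|D|_{\rm var}. \tag{16}
$$

*Step 3: expectation of the sum.* The first jump of each $W^k$ has size at most $W^*$. These jumps contribute at most $\sum_{k<h}2^kW^*\le2(W^*)^2$ to the sum in (16).

For the later jumps, let $\sigma_k=\tau_1^k\wedge T$. These stopping times are nondecreasing in $k$. Define

$$
S_k=\sum_{i\ge1}\big|W_{\tau^k_{i+1}\wedge\sigma_{k+J}}-W_{\tau_i^k\wedge\sigma_{k+J}}\big|^2 .
$$

If $k\ge h-J$, then $W^*\le2^{k+J}$, and hence $\sigma_{k+J}=T$. Every jump of $W^k$ is larger than $2^k$, so the later jumps contribute at most $S_k$ to $2^k\ell_k$.

By orthogonality of martingale increments between stopping times,

$$
\mathbb ES_k=\mathbb E|W_{\sigma_{k+J}}|^2-\mathbb E|W_{\sigma_k}|^2 .
$$

The sequence $k\mapsto\mathbb E|W_{\sigma_k}|^2$ is nondecreasing, with values in $[0,2\|d\|^2]$. Therefore $\sum_{k\in\mathbb Z}\mathbb ES_k\le2J\|d\|^2$. Altogether, the sum in (16) has expectation at most $2(J+8)\|d\|^2$.

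*Step 4: conclusion.* We have $\||D|_{\rm var}\|_2\le\sqrt T\|d\|\le2^J\|d\|$. By the Cauchy–Schwarz inequality, the last term in (16) has expectation at most $8\sqrt2\|d\|^2\le12\|d\|^2$. Thus

$$
\mathbb E|B(D,N)|\le12(J+9)\|d\|^2\le L\|d\|^2. \qquad ∎
$$

### B.4 Proof of Theorem 2

*Item 1.* By Lemmas 1 and 2, the squared Lipschitz constant of $\mathrm{Id}-\beta F$ is at most $1-\beta+\beta^2L^2$. Take $\beta=1/(2L^2)$.

*Item 2.* This is the usual extragradient argument, with errors. We show by induction that $\|m^{2k}-m^\star\|\le r:=\sqrt T\rho^{2k}$. The case $k=0$ is in Appendix A.2.

Write $z=m^{2k}$, $\bar z=m^{2k+1}$ and $z^+=m^{2k+2}$. Then

$$
\bar z=z-\alpha(F(z)-e^{2k}),\qquad z^+=z-\alpha(F(\bar z)-e^{2k+1}),
$$

where the errors have norm at most $\delta=r/5$. Since $F(m^\star)=0$ and $\rho\ge0.99$, the odd iterate satisfies

$$
\|\bar z-m^\star\|\le r+\alpha(Lr+\delta)\le1.6\,r\le2\sqrt T\rho^{2k+1}.
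$$

Put $a=\|\bar z-m^\star\|$ and $c=\|z-\bar z\|$. Expanding squares gives

$$
\|z^+-m^\star\|^2=\|z-m^\star\|^2-2\alpha\langle F(\bar z)-e^{2k+1},\bar z-m^\star\rangle+\|z^+-\bar z\|^2-c^2 .
$$

By Lemma 1, the inner product is at least $a^2/2-\delta a\ge a^2/4-\delta^2$. By Lemma 2,

$$
\|z^+-\bar z\|^2\le\alpha^2(Lc+2\delta)^2\le c^2/2+8\alpha^2\delta^2 .
$$

Using $a^2+c^2\ge\frac12\|z-m^\star\|^2$ and $\alpha\le\frac18$, we obtain

$$
\|z^+-m^\star\|^2\le(1-\alpha/4)r^2+3\alpha\delta^2\le(1-\alpha/8)r^2=\rho^4r^2 .
$$

This completes the induction.

Finally, let $\Gamma=\max_{1\le u\le T}|Y^j_u-V_u|$. By (15), $\|\Gamma\|_2\le8\sqrt T\rho^j$. Since $|v^{j+1}_t-V_t|\le\mathbb E_t\Gamma$, Doob's inequality gives the bound on the values. ∎

### B.5 Proof of Lemma 3

Let $Y$ be the clipped pathwise solution. Put $d=m-m^\star$ and $y_u=Y_u-V_u$, and define $x$ and $p$ as in Proposition 1. Then $m^+-m^\star=(1-\alpha)d+\alpha p$. Fix $t$. In this proof, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the conditional seminorm (7) and its inner product.

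*Step 1: one date.* Let $1\le u<T$, and put $h_u=V_u-g_u\ge0$. We have $h_ub_u=0$. By (8), $y_u$ is the projection of $\max\{-h_u,\ x_u-b_u\}$ onto an interval $[-l_u,c_u]$ with $l_u,c_u\in[s,3s]$. In particular, $|y_u|\le3s$.

Let $o_u=(x_u-b_u-c_u)_+$ be the amount removed by clipping from above. We claim that

$$
x_u-y_u\le b_u+o_u,\qquad x_u^2-\Big(1+\frac{b_u}{3s}\Big)y_u^2\ge2s\,o_u . \tag{17}
$$

The first inequality holds because $y_u\ge\min\{c_u,x_u-b_u\}$. For the second, we distinguish three cases.

- If $y_u=0$, then $o_u=0$ and the claim is immediate.
- If $y_u<0$, then $h_u>0$. Hence $b_u=o_u=0$ and $|y_u|\le|x_u|$.
- If $y_u>0$, then $x_u=y_u+b_u+o_u$, so $x_u^2\ge y_u^2+2y_ub_u+2y_uo_u$. The claim follows because $y_u\le3s$, and because $o_u>0$ implies $y_u=c_u\ge s$.

*Step 2: weighted monotonicity.* By Proposition 1 and (17),

$$
\mathcal E:=\|d\|^2-2\langle d,p\rangle\ \ge\ \mathbb E_tx_t^2+2s\,\mathbb E_t\sum_{u=t+1}^{T-1}w_{u+1}o_u\ \ge\ 0 . \tag{18}
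$$

*Step 3: a bound on $p$.* Let $r_u=3s-\mathbb E_uy_u$ and $\tilde r_u=\mathbb E_ur_{u+1}$. Both lie in $[0,6s]$, and $r_T=3s$. Since $\mathbb E_{u-1}p_u^2=\mathbb E_{u-1}r_u^2-\tilde r_{u-1}^2$,

$$
\|p\|^2\le\mathbb E_t\Big[9s^2w_T+\sum_{u=t+1}^{T-1}\big(w_ur_u^2-w_{u+1}\tilde r_u^2\big)\Big].
$$

By (17) and $\mathbb E_ud_{u+1}=0$,

$$
r_u-\tilde r_u=\mathbb E_u(x_u-y_u)\le b_u+\mathbb E_uo_u .
$$

By (7), $w_{u+1}b_u=3s(w_u-w_{u+1})$. Therefore

$$
\begin{aligned}
w_ur_u^2-w_{u+1}\tilde r_u^2&\le36s^2(w_u-w_{u+1})+12s\,w_{u+1}(b_u+\mathbb E_uo_u)\\
&=72s^2(w_u-w_{u+1})+12s\,w_{u+1}\mathbb E_uo_u .
\end{aligned}
$$

The first terms telescope, and (18) controls the others. This gives

$$
\|p\|^2\le72s^2+6\mathcal E\le72s^2+6\|d\|^2+12\|d\|\|p\| .
$$

Since $\|d\|\le s/100$, it follows that $\|p\|\le9s$.

*Step 4: conclusion.* By (18), $2\langle d,p\rangle\le\|d\|^2$. Hence

$$
\|(1-\alpha)d+\alpha p\|^2\le(1-\alpha)\|d\|^2+\alpha^2\|p\|^2,
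$$

which proves (9).

For $t\ge1$ we have $v_t^+-V_t=\mathbb E_ty_t$, and $|y_t|\le|x_t|$ by (17). For $t=0$ we have $v_0^+-V_0=\mathbb Ex_0$. In both cases,

$$
|v_t^+-V_t|^2\le\mathbb E_tx_t^2\le\mathcal E\le\|d\|\,(\|d\|+2\|p\|)\le19s\|d\| ,
$$

which proves (10). ∎

### B.6 Proof of Theorem 3

We show by induction that $(m^j,v^j)$ satisfies (8) with $s=s_j$, and that $|v_0^j-V_0|\le s_j$. For $j=0$, this follows from $s_0=100$ and (12).

Assume the claim for $j$, and write $s=s_j$. Since $81\cdot10^4\alpha\le\frac12$, the right side of (9) is at most $(1-\alpha/2)(s/100)^2$. Including the perturbation, we get

$$
\|m^{j+1}-m^\star\|_{t,\rho s}\le\|m^{j+1}-m^\star\|_{t,s}\le\Big(1-\frac\alpha4\Big)\frac s{100}+\frac{\alpha s}{800}=\frac{\rho s}{100}.
$$

By (10), and because $Y^j_T=V_T$, the exact value update has error at most $\sqrt{0.19}\,s\le0.44s$ at every date. After the perturbation, the error is at most $0.94s\le\rho s$. ∎

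### B.7 Proof of Proposition 2

For $k=1$, let $g_1=\frac12$ and let $g_2$ be a fair bit. If the bit is revealed at date $1$, the value is $\frac34$. If it is revealed at date $2$, the value is $\frac12$. The payoffs have the same law in both problems, so all estimates of depth $1$ agree.

Suppose that $\mathcal P^+$ and $\mathcal P^-$ satisfy the claim for $k$. Write their values as $c\pm a$, with $2a=4^{-k}$. We build two problems with horizon $2k+2$. In both, $g_1=c$ and $g_2=0$, and a fair sign $\theta$ selects the problem $\mathcal P^\theta$ that is run from date $3$ on. The sign is revealed at date $1$ in the first problem and at date $2$ in the second. The two values are $c+a/2$ and $c$, which differ by $4^{-k-1}$.

We claim that, for $i\le k$, every formula $f$ of depth $i$ is equal in both new problems to one and the same formula $f'$ of depth $i$, evaluated in $\mathcal P^\theta$. Here $f'$ does not depend on $\theta$. This is clear for $i=0$.

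Suppose that it holds for some $i\le k-1$. For $t\ge2$, the variable $\mathbb E_tf$ is $\mathbb E_{t-2}f'$, evaluated in $\mathcal P^\theta$. For $t\le1$, it is the mean of $f'$, because this mean is the same in $\mathcal P^+$ and $\mathcal P^-$. Neither expression depends on when $\theta$ is revealed, so the claim holds for $i+1$.

Every formula of depth $k$ therefore has the same mean in the two new problems. This completes the induction. ∎

### B.8 Proof of Theorem 4

*The simulated iterates.* Split each seed into independent streams, $U_t=(U_t^0,U_t^1,\dots)$. Let $U_t^j$ drive iteration $j$ at date $t$, including its recursive calls. By induction, $(m_t^j,v_t^j)$ is a function of $\xi_{1:t}$ and $U_t^0,\dots,U_t^{j-1}$. Consequently, $\Delta_t^i$ depends only on $\xi_{1:T}$ and on the streams with index below $i$ at dates $t,\dots,T$.

Let $\mathcal A_t^j=\sigma(\mathcal G_{t-1},\xi_t,U_t^0,\dots,U_t^{j-1})$. Given $\mathcal A_t^j$, the rollouts of iteration $j$ are independent. A rollout from date $u$ has the conditional law of $\Delta^i_t$ given $\mathcal G_u$. Since $\sum_{i\le j}\Delta^i_t=Y^j_t$, the errors

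$$
\zeta^j_{t|u}=\hat Y^j_{t|u}-\mathbb E_uY_t^j,\qquad u\in\{t-1,t\},
$$

are conditionally independent and centered. Thus $e^j_t=\zeta^j_{t|t}-\zeta^j_{t|t-1}$ is a martingale difference. Algorithm 3 is therefore a perturbed run of Algorithm 1 or 2 in the fixed space $\mathcal H$.

*Sampling error.* Suppose that $\|\Delta^i_t\|_2\le c\rho^i$ for all $i\le j$. Since $\rho^2\ge\frac12$,

$$
\mathbb E(\zeta^j_{t|u})^2\le\sum_{i=0}^j\frac{c^2\rho^{2i}}{K4^{j-i}}\le\frac{2c^2\rho^{2j}}K . \tag{19}
$$

If $|\Delta_t^i|\le c\rho^i$ almost surely, then (19) also holds conditionally on $\mathcal A^j_t$. In that case, Hoeffding's inequality gives

$$
\mathbb P\big(|\zeta^j_{t|u}|>a\big)\le2\exp\Big(-\frac{Ka^2}{4c^2\rho^{2j}}\Big). \tag{20}
$$

*Cost.* Let $C_j$ be the largest cost of $\mathrm{State}(j,\cdot)$. Then $C_0=0$ and

$$
C_{j+1}\le C_j+2KT\sum_{i=0}^j4^{j-i}(1+C_i).
$$

With $\Lambda=5KT$, induction gives $1+C_j\le\Lambda^j$.

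*Item 1.* Take $K=3\cdot10^4\,T$ and put $R=\sqrt T$. Suppose that $\|e^i\|\le R\rho^i/5$ for all $i<j$. Theorem 2 and (15) give

$$
\|\Delta^i_t\|_2\le8R(\rho^i+\rho^{i-1})\le17R\rho^i\quad(1\le i\le j),\qquad\|\Delta_t^0\|_2\le1+4R\le17R .
$$

By (19) with $c=17R$,

$$
\|e^j\|^2\le2T\cdot\frac{578R^2\rho^{2j}}K\le\frac{R^2\rho^{2j}}{25}.
$$

The hypothesis of Theorem 2 thus holds for every $j$.

The sampling errors in $v_0^n,\dots,v_T^n$ likewise have total second moment at most $R^2\rho^{2(n-1)}/25$. Hence

$$
\Big\|\max_t|\hat V_t-V_t|\Big\|_2\le17R\rho^{n-1}.
$$

This is at most $\epsilon$ for some $n=O(\log T\log(T/\epsilon))$. The cost is at most $\Lambda^n=(T/\epsilon)^{O(\log^2T)}$.

*Item 2.* Let $n=O(\log(1/\epsilon))$ be the least integer with $s_n\le\epsilon/2$, and take $K=10^9\,Tn^2$.

For the analysis, consider an auxiliary procedure that truncates the sampling error of each $v_t^{j+1}$ to $[-s_j/2,s_j/2]$. It does so in all recursive calls as well, and it keeps the same rule for updating $m$. The preceding paragraphs apply to it without change.

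We check by induction that the auxiliary procedure meets the hypotheses of Theorem 3. If it does so before iteration $j$, then $|Y^i_t-V_t|\le3s_i$ for $i\le j$. Hence $|\Delta^i_t|\le7s_i$. The conditional form of (19), together with $w_u\le1$, gives

$$
\|e^j\|^2_{t,s_j}\le2T\cdot\frac{98s_j^2}K\le\Big(\frac{s_j}{800}\Big)^2 .
$$

The bound on the perturbation of $v^{j+1}$ holds by construction. All outputs of the auxiliary procedure therefore have error at most $s_n\le\epsilon/2$.

Run Algorithm 3 and the auxiliary procedure with the same randomness. They coincide unless a truncation is active somewhere in the auxiliary computation. Every simulated history has the same marginal law as a true history of the same length, and its seeds are fresh. By (20), each truncation is active with probability at most $2e^{-K/784}$.

Computing all the outputs involves at most $2T\Lambda^n$ truncations. Since $\ln\Lambda\le27Tn$ and $e^{-n}\le\rho^n\le\epsilon/200$, the two procedures differ with probability at most

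$$
4T\Lambda^ne^{-K/784}\le e^{-3n}\le\epsilon^2/2 .
$$

On that event the error is at most $1$, because the outputs are projected onto $[0,1]$. The left side of (11) is thus at most $\epsilon^2/4+\epsilon^2/2$. The cost is at most

$$
\Lambda^n=(5\cdot10^9\,T^2n^2)^n=(T\log(1/\epsilon))^{O(\log(1/\epsilon))}. \qquad ∎
$$

### B.9 Proof of Corollary 1

Let $\eta=\epsilon^{2/3}$ and

$$
\tau'=\hat\tau\wedge\min\{t\ge1:|\hat V_t-V_t|>\eta\}.
$$

For $1\le t<\tau'$ we have $V_t>g_t$, which implies $V_t\le\mathbb E_tV_{t+1}$. Optional stopping gives $V_0\le\mathbb EV_{\tau'\wedge\sigma}$.

Consider the event that $|\hat V_t-V_t|\le\eta$ for all $t$. On this event, $\tau'=\hat\tau$ and $g_{\hat\tau}\ge V_{\hat\tau}-2\eta$. Since also $\bar g_\sigma\ge V_\sigma$, the payoff is at least $V_{\tau'\wedge\sigma}-2\eta$.

By (11), the complementary event has probability at most $\epsilon^2/\eta^2=\eta$. On it, the payoff is at least $V_{\tau'\wedge\sigma}-1$. The expected payoff is therefore at least $V_0-3\eta$.

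Optimal stopping is the case $\bar g_t=1$ for $t<T$ and $\sigma=T$. ∎
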